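\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\III}{\mathrm{III}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title{The combinatorial PT-DT correspondence\\ with face and loop weights}
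\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend the combinatorial PT-DT correspondence of Jenne, Webb and Young by giving an independent variable to every face of the honeycomb graph and a weight $v+v^{-1}$ to every loop of a double-dimer configuration. The two vertices then differ by an explicit automorphism built from ordinary plane partitions. This gives the correspondence for the orbifold vertex of every finite abelian subgroup of $SL_3$, with three arbitrary legs. We also prove the conjecture of Pandharipande and Thomas that the loci of stable pairs fixed by the Calabi-Yau torus are nonsingular. Our tools are a count of matrices over finite fields and a description of stable pairs by rank two lattices.
\end{abstract}

\section{Introduction}

The Calabi-Yau topological vertex attached to three partitions $\mu=(\mu_1,\mu_2,\mu_3)$ can be computed by counting boxes in two ways. Donaldson-Thomas (DT) theory counts plane partitions asymptotic to $\mu$, and Pandharipande-Thomas (PT) theory counts labelled box configurations. Jenne, Webb and Young \cite{JWY1,JWY2} proved the conjecture of \cite{PT} that the two generating functions satisfy
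\begin{equation}\label{eq:JWY}
V(\mu)=M(q)\,W(\mu),\qquad M(q)=\prod_{i\ge1}(1-q^i)^{-i}.
\end{equation}
They did so by translating $V$ into the dimer model, and $W$ into the double-dimer model, on the honeycomb graph $H$. In this paper we find what \eqref{eq:JWY} becomes when the faces of $H$ carry arbitrary weights and the loops of the double-dimer model are weighted as well.

The faces of $H$ are indexed by $\Lambda=\Z^3/\Z(1,1,1)$. A box $w\in\Z^3$ lies over the face $\bar w$, and we give it the weight $q_{\bar w}$. Let $V(\mu;q)$ and $W(\mu;q)$ be the resulting series in the variables $(q_a)_{a\in\Lambda}$, both normalized to have constant term $1$. Let $M_a(q)$ count ordinary plane partitions whose corner lies over $a$. Finally, let $g_a$ be the number of minimal generators, less the number of minimal syzygies, that the monomial ideal of the three legs has over $a$; see \eqref{eq:g} for a formula. We prove the following.

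\begin{thm}\label{thm:face}
For all partitions $\mu_1,\mu_2,\mu_3$,
\[
V(\mu;q)=\prod_{a\in\Lambda}M_a(q)^{g_a}\cdot W(\mu;\hat q),
\qquad\text{where}\qquad
\hat q_a=q_a\prod_{i=1}^3\frac{M_{a+e_i}(q)}{M_{a-e_i}(q)}.
\]
\end{thm}

If all the $q_a$ are equal, then $\hat q=q$, and since $\sum_a g_a=1$ we recover \eqref{eq:JWY}. The face weights distinguish any two plane partitions, and any two double-dimer configurations. Periodic weights give the orbifold vertex of $[\C^3/G]$ for every finite abelian $G\subset SL_3(\C)$ (Section~\ref{sec:orb}).

Weighting the loops requires noncommuting variables. For finitely supported functions $h\colon\Lambda\to\Z$ and $d\colon\Lambda\to\Z_{\ge0}$, introduce symbols $[h,d]$ which multiply by the rule
\begin{equation}\label{eq:prod}
[h,d]\,[h',d']=v^{\,h'\cdot d-h\cdot d'-\partial d\cdot d'}\,[h+h',d+d'].
\end{equation}
Here $\cdot$ is the dot product, $\delta_a$ is the indicator function of $a$, and $\partial$ is the skew-symmetric linear operator with $\partial\delta_a=\sum_i(\delta_{a+e_i}-\delta_{a-e_i})$. For a plane partition $\pi$, let $d(\pi)$ count its boxes over each face, omitting those in the legs. Let $\cT$ be the set of functions $d$ which count the boxes of some PT configuration over each face. Each $d\in\cT$ determines a double-dimer configuration $\Gamma(d)$, and we write $\ell(d)$ for its number of loops. Put
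\[
\bV=\sum_{\pi}[g,d(\pi)],\qquad
\bW=\sum_{d\in\cT}(v+v^{-1})^{\ell(d)}[g,d],\qquad
\bM_a=\sum_{\pi}[\delta_a,d(\pi)].
\]
The first sum is over plane partitions asymptotic to $\mu$, and the last is over finite plane partitions with corner at a fixed box over $a$.

\begin{thm}\label{thm:loop}
The series $\bM_a$ commute with one another, and the formula
\[
\Theta[h,d]=v^{-h\cdot d}\,[-\partial d,d]\prod_{a\in\Lambda}\bM_a^{(h+\partial d)_a}
\]
defines an algebra automorphism, independent of $\mu$. For all partitions $\mu_1,\mu_2,\mu_3$,
\[
\bV=\Theta(\bW).
\]
\end{thm}

Theorem~\ref{thm:face} is the case $v=1$. The proof also has a geometric consequence. Let $X$ be a nonsingular toric Calabi-Yau 3-fold as in \cite{PT}, covered by invariant charts $\C^3$. Let $P_n(X,\beta)$ be its moduli space of stable pairs, and let $T_0$ be the two-dimensional torus preserving the Calabi-Yau form.

\begin{thm}\label{thm:smooth}
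Every connected component of the fixed scheme $P_n(X,\beta)^{T_0}$ is an iterated $\PP^1$-bundle, with one $\PP^1$ for each loop of the double-dimer configurations at the vertices. In particular $P_n(X,\beta)^{T_0}$ is nonsingular.
\end{thm}

Nonsingularity is Conjecture~2 of \cite{PT}, where it is proved for local toric surfaces. We know of no earlier proof with three legs. It is a different statement from Theorem/Conjecture~2 of \cite{PT}, the enumerative formula which \cite{JWY2} deduces from \eqref{eq:JWY}.

Equation \eqref{eq:JWY} has been extended before. Lin \cite{Lin}, building on one-leg results of Zhang, proved it for $G=\Z_n$ acting with weights $(1,-1,0)$ when $\mu_3$ is multi-regular, and noted that it can fail otherwise. Theorem~\ref{thm:face} removes the restrictions on both the group and the legs. Kuhn, Liu and Thimm proved the equivariant K-theoretic correspondence \cite{KLT1}, which has a single box-counting variable. They also proved a descendent correspondence in the Calabi-Yau limit \cite[Theorem~1.4.9]{KLT2}. Descendents in that limit record the faces over which the boxes lie, so Theorem~\ref{thm:face} should be regarded as a box-counting counterpart of their formula; we have not carried out the comparison. The parameter $v$ of Theorem~\ref{thm:loop} is not present in that limit. Our results do not contain the K-theoretic correspondence, and our proof is not bijective.

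We prove Theorem~\ref{thm:loop} by counting the same tuples of matrices over $\F_p$ in two ways. This shows that two series are conjugate (Proposition~\ref{prop:wc}). Section~\ref{sec:DT} identifies the first series with $\bV$. Identifying the second with $\bW$ takes more work and is done in Section~\ref{sec:PT}, through the correspondences
\[
\text{PT modules}\ \longleftrightarrow\
\text{rank two lattices on the faces of }H\ \longrightarrow\
\text{double-dimer configurations}.
\]

Several ingredients have precedents. The wall-crossing approach to the DT/PT correspondence is that of \cite{Br,ST,Toda}. Conjugation in a quantum torus, and its relation to cluster transformations, comes from \cite{KS,Moz,Nag}. Framed quivers with potential are used for a single line in \cite{DR}, and for three legs in the residue calculations of \cite{KN}. Our evaluation of exponential sums is an elementary form of the torus argument of \cite{BBS}. Configurations of lattices on the regions of a planar diagram are studied in \cite{FKK}. The appearance of double dimers in PT theory was discovered in \cite{JWY1}; our proof does not use the condensation recurrence or \eqref{eq:JWY}.

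\section{Definitions}\label{sec:def}

Fix $\mu$, regard each $\mu_i$ as a subset of $\Z_{\ge0}^2$, and read the indices $1,2,3$ cyclically. Let
\[
\Cyl_i=\{w\in\Z^3:(w_{i+1},w_{i+2})\in\mu_i\},\qquad
C=\Z^3_{\ge0}\cap(\Cyl_1\cup\Cyl_2\cup\Cyl_3).
\]
Let $\II$ and $\III$ be the finite sets of boxes lying in exactly two and exactly three cylinders. Write $\one=(1,1,1)$. We use $e_i$ both for a basis vector of $\Z^3$ and for its class in $\Lambda$, and we also think of $a\in\Lambda$ as a \emph{diagonal} in $\Z^3$. The arrows $a\to a+e_i$ make $\Lambda$ the vertex set of a triangular lattice, and $H$ is its dual graph. For a finitely supported $D\colon\Z^3\to\Z$, put $\bar D_a=\sum_{\bar w=a}D_w$.

An \emph{upper set} is a nonempty proper subset $U\subset\Z^3$ closed under adding each $e_i$. It has a lowest point on every diagonal. For $n\colon\Z^3\to\Z$ define
\[
(\nabla n)_w=\sum_{S\subseteq\{1,2,3\}}(-1)^{|S|}\,n_{w-\sum_{i\in S}e_i}.
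\]
On a diagonal $a$, the function $\nabla 1_U$ vanishes except at the lowest point $u$ of $U$, because elsewhere the eight points in the sum are all inside or all outside $U$. Its value at $u$ is
\begin{equation}\label{eq:kappa}
\kappa_U(a)=1-\#\{i:u-e_i\in U\}+\#\{i:u+e_i-\one\in U\}.
\end{equation}

The algebra of Theorem~\ref{thm:loop} is the direct sum, over $h$, of the spaces of formal sums $\sum_d c_d[h,d]$ with $c_d\in\Z[v^{\pm1}]$. Each coefficient of a product is a finite sum, and a formal sum with $c_0=1$ is invertible. The map $\Theta$ is applied term by term. This makes sense, and $\Theta$ is bijective, because $\Theta[h,d]$ is $[h,d]$ plus terms $[h,d']$ with $d'>d$.

Let $k$ be a field, $R=k[x_1,x_2,x_3]$, $\fm=(x_1,x_2,x_3)$ and $t=x_1x_2x_3$. The ring $R$ is graded by $\Z^3$, and hence by $\Lambda$. The word \emph{graded} by itself always refers to $\Z^3$. Let $\varphi=(\varphi_{\beta\alpha})$ be a finite graded presentation of an $R$-module $E$, with generators in degrees $\xi_\alpha$ and relations in degrees $\eta_\beta$. Thus $\varphi_{\beta\alpha}$ is zero or a multiple of $x^{\eta_\beta-\xi_\alpha}$. We call $\varphi$ \emph{separated} if there is no pair with $\xi_\alpha\le\eta_\beta-\one$ in the product order. Put
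\[
K=\sum_\alpha\delta_{\xi_\alpha}-\sum_\beta\delta_{\eta_\beta},\qquad
g=\bar K,\qquad N(\varphi)=\ker H^3_\fm(\varphi).
\]
Recall that $H^3_\fm(R)$ has basis $\{x^w:w\le-\one\}$. So $N(\varphi)$ is the graded dual of the cokernel of the transposed presentation $\varphi^T$, which has generators in degrees $\one-\eta_\beta$ and relations in degrees $\one-\xi_\alpha$. If $\varphi$ is separated, so is $\varphi^T$.

Let $\sigma(j)=1$ for $j\ge1$ and $\sigma(j)=-1$ for $j\le0$, so that $\sigma(1-j)=-\sigma(j)$. The \emph{index} of a finitely supported $D\colon\Z^3\to\Z_{\ge0}$ is
\[
\iota(D)=\sum_{j\in\Z}\sigma(j)\sum_{w\in\Z^3}
\Bigl(\sum_iD_wD_{w+e_i-j\one}-D_wD_{w-j\one}+K_wD_{w-j\one}\Bigr).
\]
We compute it one box at a time, using
\begin{equation}\label{eq:incr}
\iota(D+\delta_w)-\iota(D)=1+\sum_{j}\sigma(j)\,(K-\nabla D)_{w+j\one}.
\end{equation}
To check this, expand the left side. The term quadratic in $\delta_w$ is $-\sigma(0)=1$. The other terms are
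\[
\sum_j\sigma(j)\Bigl(K_{w+j\one}-D_{w+j\one}+\sum_iD_{w+j\one-e_i}\Bigr)
+\sum_j\sigma(j)\Bigl(\sum_iD_{w+e_i-j\one}-D_{w-j\one}\Bigr),
\]
and replacing $j$ by $1-j$ in the second sum gives \eqref{eq:incr}.

Let $\Quot_D(E)$ and $\Sub_D(N)$ denote the sets of graded quotients of $E$, and of graded submodules of $N$, with dimension function $D$. The identity linking the two theories is the following. It is proved in Section~\ref{sec:wc}.

\begin{prop}\label{prop:wc}
Let $p$ be a prime, $k=\F_p$ and $v=\sqrt p$. There is an invertible series $\bZ=\sum_dz_d[0,d]$ with complex coefficients such that, for every separated presentation $\varphi$,
\[
\Bigl(\sum_Dv^{\iota(D)}\,|\Quot_D(E)|\;[g,\bar D]\Bigr)\,\bZ
=\bZ\,\Bigl(\sum_Dv^{\iota(D)}\,|\Sub_D(N(\varphi))|\;[g,\bar D]\Bigr).
\]
\end{prop}

\section{DT}\label{sec:DT}

\subsection{DT box configurations}

A \emph{plane partition asymptotic to $\mu$} is an order ideal $\pi\subset\Z^3_{\ge0}$ which contains $C$ and has $\pi\setminus C$ finite. With $d(\pi)=\overline{1_{\pi\setminus C}}$ and $q^d=\prod_aq_a^{d_a}$, we set
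\[
V(\mu;q)=\sum_\pi q^{d(\pi)}.
\]
The series $M_a$ is $V(\emptyset,\emptyset,\emptyset;q)$ with each $q_b$ replaced by $q_{a+b}$. The usual normalization multiplies both $V$ and $W$ by the monomial $\prod_{w\in\II}q_{\bar w}^{-1}\prod_{w\in\III}q_{\bar w}^{-2}$, which we omit.

Let $I\subset R$ be spanned by the monomials whose exponents lie in the upper set $U_\mu=\Z^3_{\ge0}\setminus C$. The plane partitions asymptotic to $\mu$ correspond to the finite-dimensional graded quotients of $I$. Let $R_i=R[x_i^{-1}]$, and let $J_i\subset R_i$ be spanned by the monomials outside $\Cyl_i$.

\begin{lemma}\label{lem:pres}
The minimal graded presentation $\varphi$ of $I$ is injective and separated, and $K=\nabla1_{U_\mu}$.
\end{lemma}

\begin{proof}
The module $R/I$ embeds in $\bigoplus_iR_i/J_i$, in which no nonzero element is killed by $\fm$. By the Auslander-Buchsbaum formula, $I$ has projective dimension at most one, so $\varphi$ is injective. Comparing Hilbert series gives $K=\nabla1_{U_\mu}$.

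If $\xi_\alpha\le\eta-\one$, then $x^{\eta-\one}\in I$. The degree $\eta$ part of the Koszul complex of $I$ is then the degree $\one$ part of the Koszul complex of $R$, which is exact. Hence $\mathrm{Tor}_1(I,k)_\eta=0$, and $\eta$ is not the degree of a minimal relation.
\end{proof}

In particular $g=\bar K$ does not depend on $k$. Write $z^a$ for the element $a$ of the group ring of $\Lambda$, and $z_i=z^{e_i}$. Inclusion-exclusion on the three cylinders gives
\begin{multline}\label{eq:g}
\sum_ag_az^a=1-\sum_i(1-z_{i+1})(1-z_{i+2})\sum_{(j,l)\in\mu_i}z_{i+1}^jz_{i+2}^l\\
+(1-z_1)(1-z_2)(1-z_3)\Bigl(\sum_{w\in\II}z^{\bar w}+2\sum_{w\in\III}z^{\bar w}\Bigr).
\end{multline}

\subsection{The index in DT theory}

\begin{lemma}\label{lem:DT}
If $\pi$ is asymptotic to $\mu$, then $\iota(1_{\pi\setminus C})=0$. Hence for $E=I$ the first series in Proposition~\ref{prop:wc} is $\bV$.
\end{lemma}

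\begin{proof}
Build $\pi$ from $C$ one box at a time. At each stage $K-\nabla D=\nabla1_U$, where $U$ is the set of boxes of the octant not yet used, and the next box $w$ is a minimal element of $U$. On the diagonal of $w$, the function $\nabla1_U$ is supported at $w$, with value $1$ by \eqref{eq:kappa}. So the increment \eqref{eq:incr} is $1+\sigma(0)=0$.
\end{proof}

\section{PT}\label{sec:PT}

\subsection{PT modules and lattices}

Following \cite[Section 2]{PT}, put
\[
N=(R_1/J_1\oplus R_2/J_2\oplus R_3/J_3)\big/R\cdot(1,1,1).
\]
The \v{C}ech complex of $R/I$ shows that $N=H^1_\fm(R/I)$. The long exact sequences of local cohomology then give $N\cong H^2_\fm(I)\cong N(\varphi)$, for $\varphi$ as in Lemma~\ref{lem:pres}.

Let $\Gr_d$ be the projective scheme of $\Lambda$-graded submodules $Q\subset N$ with $\dim Q_a=d_a$. Its points over a $k$-algebra $B$ are the $\Lambda$-graded $R\otimes B$-submodules $Q\subset N\otimes B$ for which $Q_a$ is a direct summand of $N_a\otimes B$ of rank $d_a$. Taking $k=\C$, we set
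\[
\cT=\{d:\Gr_d\ne\emptyset\},\qquad W(\mu;q)=\sum_d\chi(\Gr_d)\,q^d .
\]
The torus $(\C^*)^3$ acts on $\Gr_d$, and its fixed points are the graded submodules, that is, the labelled box configurations of \cite{PT}. Euler characteristic can be computed on the fixed locus. So $W$ is the PT vertex of \cite{PT,JWY1}, with weight $q_{\bar w}$ for a box at $w$.

Let $Y=k^3/k(1,1,1)$, and let $Y_1,Y_2,Y_3$ be the images of the coordinate lines. Inside $\cL=k[x_1^{\pm1},x_2^{\pm1},x_3^{\pm1}]\otimes Y$, consider the modules
\[
F^+=\sum_iR_i\otimes Y_i,\qquad F^-=\sum_iJ_i\otimes Y_i .
\]
The kernel of $\bigoplus_iR_i\to F^+$ is $R\cdot(1,1,1)$, so $F^+/F^-\cong N$. The weight spaces are the following subspaces of $Y$:
\begin{equation}\label{eq:table}
\begin{array}{l|c|c}
 &F^+_w&F^-_w\\ \hline
w\ge0&Y&\sum_{i:\,w\notin\Cyl_i}Y_i\\
w_i\text{ is the only negative coordinate}&Y_i&0\text{ if }w\in\Cyl_i,\text{ and }Y_i\text{ if not}\\
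\text{two or three negative coordinates}&0&0
\end{array}
\end{equation}

Each $\Lambda$-homogeneous piece $\cL_a$ is a free $k[t^{\pm1}]$-module of rank two. A \emph{lattice} of degree $a$ is a finitely generated $k[t]$-submodule spanning $\cL_a$; examples are $F^\pm_a$. A \emph{$B$-lattice} is a $B[t]$-module $F$ with $F_0\otimes B\subset F\subset F_1\otimes B$ for some lattices $F_0,F_1$, such that $(F_1\otimes B)/F$ is projective over $B$ of constant rank. Its \emph{volume} is
\[
\vol F=\operatorname{rank}\bigl(F/(F_0\otimes B)\bigr)-\dim(F^-_a/F_0),
\]
for any sufficiently small $F_0$. If $F\subset F'$ are $B$-lattices, then $F'/F$ is projective of rank $\vol F'-\vol F$. Multiplication by a monomial changes the volumes of all $B$-lattices of a given degree by the same amount, and this amount is $-2$ for $t$.

\begin{lemma}\label{lem:lat}
The $B$-points of $\Gr_d$ correspond to the families $(F_a)_{a\in\Lambda}$ of $B$-lattices such that $\vol F_a=d_a$ and $x_iF_a\subset F_{a+e_i}$ for all $a$ and $i$, and $F_a=F_a^-\otimes B$ for all but finitely many $a$.
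\end{lemma}

\begin{proof}
The preimage of $Q$ in $F^+\otimes B$ is such a family. Conversely, given a family, we must show that $F=\bigoplus_aF_a$ lies between $F^-\otimes B$ and $F^+\otimes B$.

If $f\in J_i\otimes Y_i$ is homogeneous, then $x_i^{-n}f\in F^-$ for all $n$. For large $n$ this element has a degree in which $F$ and $F^-\otimes B$ agree, so $f\in F$.

If $f\in F_a$, then $x_i^nf\in F^-\otimes B\subset F^+\otimes B$ for every $i$ and all large $n$. By \eqref{eq:table}, $F^+_w=\bigcap_iF^+_{w+ne_i}$ for large $n$. Hence $f\in F^+\otimes B$.
\end{proof}

\subsection{PT theory and the double-dimer model}

Suppose that $\Gr_d(k)\neq\emptyset$. Give the edge of $H$ dual to the arrow $a\to a+e_i$ the multiplicity
\[
\operatorname{rank}(F_{a+e_i}/x_iF_a)=\dim(F^-_{a+e_i}/x_iF^-_a)+d_{a+e_i}-d_a .
\]
The right side shows that this depends only on $d$, and that the multiplicities determine $d$. The three arrows of a triangle compose to $t$, so the multiplicities at each vertex of $H$ add up to $2$. We have therefore defined a double-dimer configuration $\Gamma(d)$. (If $d$ counts the boxes of a labelled $AB$ configuration, then $\Gamma(d)$ is the tripartite configuration $D_{(A,B)}$ of \cite{JWY1}. We will not need this.)

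The edges of multiplicity one form disjoint \emph{curves}, each a loop or a doubly infinite path. They cut the plane into \emph{regions}, which we regard as sets of faces. Each curve borders exactly one region on each side. The finite regions are in bijection with the loops, each being the region just inside its outer boundary. The region just outside a loop is either infinite or just inside a surrounding loop.

Call two $B$-lattices \emph{equivalent} if one is a Laurent monomial times the other. Call the classes of $F$ and $F'$ \emph{adjacent} if, for some Laurent monomial $m$,
\[
tF'\subset mF\subset F'\quad\text{and}\quad\operatorname{rank}(F'/mF)=1 .
\]
This relation is symmetric. The classes adjacent to that of $F'$ correspond to the rank one direct summands of the rank two projective module $F'/tF'$.

\begin{prop}\label{prop:tower}
Whether $\Gr_d(k)$ is empty does not depend on $k$. If it is nonempty, then $\Gamma(d)$ has finitely many loops and $\Gr_d$ is an iterated $\PP^1$-bundle of dimension $\ell(d)$. More precisely, the lattices of a point of $\Gr_d$ have a single class on each region, and this class is fixed on the infinite regions. A point is specified by working inwards and choosing, for the region just inside each loop, any class adjacent to the class just outside.
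\end{prop}

\begin{proof}
Fix $F^0\in\Gr_d(k)$, and let $F$ be any $B$-point. For every arrow we have
\[
tF_{a+e_i}\subset x_iF_a\subset F_{a+e_i}.
\]
Comparing volumes, the second inclusion is an equality if the multiplicity is $0$, and the first is an equality if it is $2$. If it is $1$, the two classes are adjacent. So the class of $F_a$ is constant on regions, and the classes on the two sides of a curve are adjacent. An infinite region contains a face with $d_a=0$, where $F_a=F_a^-\otimes B=F^0_a\otimes B$. So its class is that of $F^0$.

Conversely, take an assignment of classes to regions which differs from that of $F^0$ only on finitely many finite regions, and is adjacent across every curve. The volumes of the degree $0$ members of a class form a coset of $2\Z$, and adjacent classes have opposite parity. By induction inwards, every region has the same parity as it has for $F^0$. Hence the class assigned to the face $a$ contains exactly one lattice $F_a$ of degree $a$ and volume $d_a$.

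Consider an arrow $a\to a+e_i$. If its multiplicity is even, then $x_iF_a=t^jF_{a+e_i}$ for some $j$, and volumes force $j\in\{0,1\}$. If its multiplicity is one, then $t^jx_iF_a$ has corank one in $F_{a+e_i}$ for some $j$, and volumes force $j=0$. In both cases $x_iF_a\subset F_{a+e_i}$. By Lemma~\ref{lem:lat} we obtain a $B$-point of $\Gr_d$.

It follows that $\Gamma(0)$ has no loops. Otherwise we could change the class inside an innermost loop and obtain a second point of $\Gr_0$. So every loop of $\Gamma(d)$ uses one of the finitely many edges where $\Gamma(d)$ and $\Gamma(0)$ differ, and there are finitely many loops.

Now order the loops so that each comes before those it surrounds. The only conditions left are one adjacency for each loop, since those across infinite paths hold for $F^0$. Each successive choice is a point of the projectivization of a rank two bundle over the space of earlier choices. This holds for every $B$, so it describes the scheme $\Gr_d$.

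Finally, call a graded lattice \emph{standard} if its weight spaces are among $0,Y_1,Y_2,Y_3,Y$. The lattices $F_a^-$ are standard. Every standard lattice has a standard neighbour, obtained by lowering the dimension of its lowest nonzero weight space by one. So if $\Gr_d(k)$ is nonempty, it has a point made of standard lattices. The same list of weight spaces defines a point over any field.
\end{proof}

In particular $\chi(\Gr_d)=2^{\ell(d)}$ for $d\in\cT$.

\subsection{The index in PT theory}

Let $Q\subset N$ be a graded submodule with dimension function $D$, put $d=\bar D$, and let $F\subset F^+$ be the preimage of $Q$. The function $n_w=\dim F_w$ equals $n^-_w+D_w$, where $n^-_w=\dim F^-_w$. It can be written as $1_{U_1}+1_{U_2}$ for upper sets $U_1\supset U_2$. For any function of this form, put
\[
\rho(a)=\#\{w:\bar w=a,\ n_w=1\}.
\]
If $\rho(a)>0$, the one-dimensional weight spaces of $F_a$ are all the same line in $Y$, which we call the \emph{label} of $a$. Both $\rho$ and the label depend only on the class of $F_a$.

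The graded neighbours of $F_a$ correspond to homogeneous lines in $F_a/tF_a$, so there are two cases.
\begin{itemize}
\item[(i)] If $\rho(a)=0$, then $F_a/tF_a$ is concentrated in one degree. Every neighbour is graded and has $\rho=1$.
\item[(ii)] If $\rho(a)>0$, then $F_a/tF_a$ has two distinct degrees. There are exactly two graded neighbours, with $\rho=\rho(a)+1$ and $\rho=\rho(a)-1$. They have the same label as $a$ whenever they have a label.
\end{itemize}
Thus $\rho$ is constant on regions and changes by $\pm1$ across each curve, and the label is constant on each connected component of $\{\rho\ge1\}$. For a loop $\gamma$, write $\rho_{\rm in}(\gamma)$ and $\rho_{\rm out}(\gamma)$ for the values just inside and just outside it.

\begin{lemma}\label{lem:PTindex}
We have $\iota(D)=\sum_\gamma\bigl(\rho_{\rm out}(\gamma)-\rho_{\rm in}(\gamma)\bigr)$, the sum being over the loops of $\Gamma(d)$.
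\end{lemma}

\begin{proof}
Let $\Delta$ be the triangulated hexagon with vertices $\bar w$ for $w\in\{0,\dots,L\}^3$. Take $L$ so large that the support of $d$ and all the loops lie in its interior, and $\II\cup\III\subset\{0,\dots,L-1\}^3$. Let $\Delta_m$ be the full subcomplex on the vertices with $\rho\ge m$, and put $e(n)=\sum_{m\ge1}\chi(\Delta_m)$. We show that both sides of the lemma equal $e(n^-)-e(n)$.

\emph{The left side.} By \eqref{eq:table}, $n^-=\sum_i1_{J_i}-1_{U_\mu}$, where $1_{J_i}$ is the indicator function of the exponents occurring in $J_i$. Since $1_{J_i}$ is invariant under translation by $e_i$, it is killed by $\nabla$. Therefore $K-\nabla D=-\nabla n$.

Pass from $n^-$ to $n$ by adding boxes one at a time, first to $U_1$ and then to $U_2$, so that they remain nested upper sets. The quantities $\iota$, $\rho$ and $e$ are defined at every stage. Suppose that $w$ is added to one of the two sets, $U$, and let $U'$ be the other. Put $a=\bar w$, and let $u$ be the lowest point of $U'$ on $a$. Before the step, the lowest points of $U$ on the diagonals $a$, $a+e_i$ and $a-e_i$ are
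\[
w+\one,\qquad w+e_i,\qquad w+\one-e_i .
\]
In particular $\kappa_U(a)=1$. The point $u$ is above $w$ if $U=U_1$, and weakly below $w$ if $U=U_2$. By \eqref{eq:incr}, the index changes by $-\kappa_{U'}(a)$ in the first case and by $+\kappa_{U'}(a)$ in the second.

The step moves $\rho(a)$ between $m-1$ and $m$ for some $m\geq1$, and changes no other value of $\rho$. So $\Delta_m$ gains the vertex $a$ in the first case and loses it in the second. Accordingly $e$ changes by $+(1-\chi(S))$ or $-(1-\chi(S))$, where $S$ is the full subcomplex on the neighbours of $a$ with $\rho\ge m$. The six neighbours form a cycle in which $a+e_i$ is joined to $a-e_j$ for $j\ne i$. Put
\[
c_1=\#\{i:u-e_i\in U'\},\qquad c_2=\#\{i:u+e_i-\one\in U'\}.
\]
The lowest point of $U'$ on $a-e_i$ is $u-e_i$ or $u-e_i+\one$, and on $a+e_i$ it is $u+e_i-\one$ or $u+e_i$. Comparing with the lowest points of $U$ gives the following.
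\begin{itemize}
\item If $U=U_1$, then $a-e_i\in S$ exactly when $u-e_i\notin U'$, and $a+e_i\in S$ exactly when $u+e_i-\one\notin U'$. Each vertex $a-e_i$ of $S$ has both of its neighbours on the cycle in $S$. So $\chi(S)=(3-c_2)-(3-c_1)=c_1-c_2$.
\item If $U=U_2$, the same criteria hold with $\in$ in place of $\notin$. Each vertex $a+e_i$ of $S$ has both of its neighbours on the cycle in $S$. So again $\chi(S)=c_1-c_2$.
\end{itemize}
In both cases $1-\chi(S)=\kappa_{U'}(a)$ by \eqref{eq:kappa}. Hence $\iota+e$ never changes, and $\iota(D)=e(n^-)-e(n)$.

\emph{The right side.} The boundary $\partial\Delta$ consists of three arcs, the $i$th formed by the vertices $\bar w$ with $w_i=0$ and $\max_jw_j=L$. On these diagonals $F=F^-$. For such a $w$, \eqref{eq:table} gives $n^-_w=2$ and
\[
\rho(\bar w)=\#\{j\ge1:x^{w-j\one}\in J_i\},
\]
with label $Y_i$ when $\rho>0$. This number is weakly increasing in $w_{i+1}$ and $w_{i+2}$, and it vanishes at both ends of the arc. So $\Delta_m$ meets each arc in an interval or not at all. Intervals on different arcs have different labels, so they lie in different components of $\Delta_m$. Thus the number of components of $\Delta_m$ which meet $\partial\Delta$ is the same for $n$ as for $n^-$.

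Now $\chi(\Delta_m)$ is the number of components of $\Delta_m$ less the number of its holes. By taking outer boundaries, the components which miss $\partial\Delta$ correspond to the loops with $(\rho_{\rm out},\rho_{\rm in})=(m-1,m)$. The holes correspond to the components of $\{\rho<m\}$ which miss $\partial\Delta$, and so to the loops with $(\rho_{\rm out},\rho_{\rm in})=(m,m-1)$. Since $\Gamma(0)$ has no loops, summing over $m$ gives $e(n)-e(n^-)=\sum_\gamma(\rho_{\rm in}-\rho_{\rm out})$.
\end{proof}

\begin{cor}\label{cor:PT}
For $E=I$, the second series in Proposition~\ref{prop:wc} is $\bW$.
\end{cor}

\begin{proof}
For $d\in\cT$ we sum $v^{\iota}$ over the graded points of $\Gr_d(\F_p)$. By Proposition~\ref{prop:tower} these are chosen one loop at a time, and by Lemma~\ref{lem:PTindex} each choice carries the factor $v^{\rho_{\rm out}-\rho_{\rm in}}$. In case (i) the choices at a loop contribute $(p+1)v^{-1}=v+v^{-1}$. In case (ii) they contribute $v^{-1}+v$. The total is $(v+v^{-1})^{\ell(d)}$.
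\end{proof}

\subsection{Nonsingularity of the fixed loci}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
On each chart $\C^3$ of $X$, the character group of $T_0$ is $\Lambda$. Choose a partition for each compact invariant line, and the empty partition for each noncompact one. This gives a triple $\mu$ in each chart. Choose also a function $d$ in each chart.

A $B$-point $Q$ of $\Gr_d$ has a preimage in $\bigoplus_i(R_i/J_i)\otimes B$, with the section $(1,1,1)$. These preimages glue to a $T_0$-fixed family of stable pairs. Letting the choices range over those with invariants $n$ and $\beta$, we obtain a morphism
\[
\coprod\ \prod_{\text{charts}}\Gr_d\longrightarrow P_n(X,\beta)^{T_0}.
\]
We show that it is bijective on $B$-points for every Artinian local $\C$-algebra $B$ with residue field $\C$. It is then \'etale and bijective, hence an isomorphism, and Proposition~\ref{prop:tower} finishes the proof.

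Let $(\mathcal F,s)$ be a $T_0$-fixed family over $B$. Stable pairs have no automorphisms, so on a chart $\mathcal F$ is a $B$-flat $\Lambda$-graded module with $s$ in degree $0$. The torus $T_0$ acts freely away from the axes and fixes only the origin. So $\mathcal F$ is supported on the axes, and the cokernel of $s$ is supported at the origin. In particular $\mathcal F[x_1^{-1}]$ is a flat $\Lambda$-graded quotient of $R_1\otimes B$, killed by powers of $x_2$ and $x_3$.

We claim that its kernel is a monomial ideal. The degree $a$ part of $R_1\otimes B$ is $B[t]m_a$ for a monomial $m_a$. By flatness, the degree $a$ part of the kernel is generated by $h_am_a$ for a monic polynomial $h_a\in B[t]$. For each arrow we have
\[
x_ih_am_a=c\,h_{a+e_i}m_{a+e_i}
\]
for a monic polynomial $c$. Around a triangle these three polynomials $c$ have product $t$, so each is $1$ or $t$. Hence $h_a$ is a power of $t$ if and only if $h_{a+e_i}$ is. Since $h_a=1$ in the degree of a high power of $x_2$, every $h_a$ is a power of $t$. This proves the claim. So $\mathcal F[x_1^{-1}]=(R_1/J_1)\otimes B$ for a unique partition $\mu_1$, and likewise for $x_2$ and $x_3$.

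By purity, the map $\mathcal F\to\bigoplus_i\mathcal F[x_i^{-1}]$ is injective on the closed fibre. Since $B$ is Artinian and both sides are flat, it is injective with flat cokernel. It sends $s$ to $(1,1,1)$. So on each chart $\mathcal F$ is the preimage of a unique $B$-point of some $\Gr_d$. The partitions match on overlaps, which gives the required inverse.
\end{proof}

\section{The wall-crossing identity}\label{sec:wc}

We now prove Proposition~\ref{prop:wc}. Fix a nontrivial character $\psi\colon\F_p\to\C^*$. For each $d$, let $A=\bigoplus_aA_a$ with $A_a=\F_p^{d_a}$, and let $G_d=\prod_aGL(A_a)$. A \emph{framed triple} $(X,u,f)$ consists of linear maps $X_1,X_2,X_3$ on $A$ with $X_iA_a\subset A_{a+e_i}$, vectors $u_\alpha\in A_{\bar\xi_\alpha}$, and covectors $f_\beta\in A_{\bar\eta_\beta}^*$. The $X_i$ need not commute, so we fix an order for the factors of each monomial $\varphi_{\beta\alpha}$. Put
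\[
\Phi(X)=\tr X_1[X_2,X_3],\qquad
\Phi(X,u,f)=\Phi(X)+\sum_{\alpha,\beta}f_\beta\bigl(\varphi_{\beta\alpha}(X)u_\alpha\bigr).
\]
Define
\[
Z_d=\frac1{|G_d|}\sum_X\psi(\Phi(X)),\qquad
Z^{\rm all}_d=\frac1{|G_d|}\sum_{(X,u,f)}\psi(\Phi(X,u,f)).
\]
Let $Z_d^{\rm DT}$ be the part of $Z_d^{\rm all}$ in which the $u_\alpha$ generate $A$ under the $X_i$. Let $Z_d^{\rm PT}$ be the part in which no nonzero $\Lambda$-graded $X$-stable subspace is killed by all the $f_\beta$. Finally, put
\[
s=\sum_\alpha\delta_{\bar\xi_\alpha},\qquad r=\sum_\beta\delta_{\bar\eta_\beta},\qquad
\langle d,d'\rangle=\sum_ad_ad'_a-\sum_{a,i}d_ad'_{a+e_i}.
\]
Then $g=s-r$ and $\langle d,d'\rangle-\langle d',d\rangle=-\partial d\cdot d'$.

\subsection{Two decompositions}

Sort the framed triples by the subspace $A'$ which the $u_\alpha$ generate. Let $d'$ be its dimension vector and $d''=d-d'$. There are $|G_d|/(|G_{d'}||G_{d''}|p^{d'\cdot d''})$ subspaces with dimension vector $d'$. Given $A'$, the value of $\Phi$ is its value on the framed triple $A'$ plus its value on the unframed triple $A/A'$. It does not involve the off-diagonal blocks of the $X_i$, which have $\sum_{a,i}d''_ad'_{a+e_i}$ entries. Nor does it involve the $r\cdot d''$ entries of the $f_\beta$ on a complement of $A'$. Therefore
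\[
Z_d^{\rm all}=\sum_{d'+d''=d}p^{-\langle d'',d'\rangle+r\cdot d''}\,Z^{\rm DT}_{d'}Z_{d''}.
\]
Sort instead by the largest $\Lambda$-graded $X$-stable subspace $A''$ killed by the $f_\beta$, and let $d''$ be its dimension vector. Now the framed triple is $A/A''$, and the components of the $u_\alpha$ in $A''$ are free. So
\[
Z_d^{\rm all}=\sum_{d'+d''=d}p^{-\langle d',d''\rangle+s\cdot d''}\,Z_{d''}Z^{\rm PT}_{d'}.
\]

Put $\lambda(d)=\langle d,d\rangle-(r+s)\cdot d$, and multiply both formulas by $v^{\lambda(d)}$. After absorbing $v^{\lambda(d')}$ and $v^{\langle d'',d''\rangle}$ into the two factors, the remaining exponent of $v$ is $-\partial d'\cdot d''-g\cdot d''$ in the first formula and $-\partial d''\cdot d'+g\cdot d''$ in the second. By \eqref{eq:prod}, this says that
\begin{equation}\label{eq:conj}
\Bigl(\sum_dv^{\lambda(d)}Z_d^{\rm DT}[g,d]\Bigr)\bZ
=\bZ\Bigl(\sum_dv^{\lambda(d)}Z_d^{\rm PT}[g,d]\Bigr),
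\qquad \bZ=\sum_dv^{\langle d,d\rangle}Z_d\,[0,d].
\end{equation}
The series $\bZ$ has constant term $1$ and does not depend on $\varphi$. It remains to evaluate the two sums in parentheses.

\subsection{Evaluating the sums}

\begin{lemma}\label{lem:eval}
If $\varphi$ is separated, then
\[
v^{\lambda(d)}Z_d^{\rm DT}=\sum_{\bar D=d}v^{\iota(D)}|\Quot_D(E)|,\qquad
v^{\lambda(d)}Z_d^{\rm PT}=\sum_{\bar D=d}v^{\iota(D)}|\Sub_D(N(\varphi))|.
\]
\end{lemma}

\begin{proof}
Suppose that the $u_\alpha$ generate $A$. For $w\in\Z^3$, let $A^w\subset A_{\bar w}$ be spanned by the vectors $m(X)u_\alpha$, where $m$ is a word with $\xi_\alpha+\deg m\in\{w,w-\one,w-2\cdot\one,\dots\}$. This gives a finite increasing filtration of each $A_a$, with three properties:
\begin{itemize}
\item $X_iA^w\subset A^{w+e_i}$ for all $i$ and $w$;
\item $u_\alpha\in A^{\xi_\alpha}$ for all $\alpha$;
\item the images of the $u_\alpha$ generate the associated graded space.
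\end{itemize}
Conversely, if a finite filtration has these properties, then by induction along each diagonal it is the one just defined, and the $u_\alpha$ generate $A$.

So we may sum over filtrations first. Let $D_w=\dim A^w/A^{w-\one}$. The group $G_d$ acts transitively on the filtrations of type $D$. The stabilizer has order
\[
|G_D|\;p^{\sum_{j\ge1}\sum_wD_wD_{w-j\one}},\qquad\text{where }G_D=\prod_wGL_{D_w}(\F_p).
\]
Fix one such filtration, and split it as $A=\bigoplus_{w\in\Z^3}A_w$. The compatible data are
\[
X_i=\sum_{j\ge0}X_i^{(j)},\qquad u_\alpha=\sum_{j\ge0}u^{(j)}_\alpha,\qquad f\text{ arbitrary},
\]
where $X_i^{(j)}$ has degree $e_i-j\one$, the vector $u_\alpha^{(j)}$ lies in $A_{\xi_\alpha-j\one}$, and $(X^{(0)},u^{(0)})$ generates $A$.

Generation implies that $A_w=0$ unless $w\ge\xi_\alpha$ for some $\alpha$. Since $\varphi$ is separated,
\begin{equation}\label{eq:sep}
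D_{\eta_\beta-j\one}=0\qquad\text{for all $\beta$ and all }j\ge1 .
\end{equation}
The vector $\varphi_{\beta\alpha}(X)u_\alpha$ has components only in the degrees $\eta_\beta-j\one$ with $j\ge0$, so it equals its leading term. Also, only terms of total degree $0$ contribute to a trace. Hence
\[
\Phi(X,u,f)=\sum_i\tr X_i^{(1)}\bigl[X^{(0)}_{i+1},X^{(0)}_{i+2}\bigr]
+\sum_\beta f_\beta\Bigl(\sum_\alpha\varphi_{\beta\alpha}(X^{(0)})u^{(0)}_\alpha\Bigr).
\]

For fixed $(X^{(0)},u^{(0)})$, this is a linear form in the remaining coordinates. So the sum of $\psi(\Phi)$ over those coordinates vanishes unless the form is zero. The maps $X_i^{(1)}$ and $[X^{(0)}_{i+1},X^{(0)}_{i+2}]$ have opposite degrees, and the trace pairing is perfect. Thus the form is zero exactly when the $X_i^{(0)}$ commute and the $u_\alpha^{(0)}$ satisfy the relations of $E$. The group $G_D$ acts freely on such pairs $(X^{(0)},u^{(0)})$, and its orbits are the elements of $\Quot_D(E)$. Counting the remaining coordinates, we get
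\[
Z_d^{\rm DT}=\sum_{\bar D=d}p^{\,r\cdot d+\sum_{j\ge1}\varepsilon_j}\,|\Quot_D(E)|,
\]
where
\[
\varepsilon_j=\sum_{w,i}D_wD_{w+e_i-j\one}-\sum_wD_wD_{w-j\one}+\sum_\alpha D_{\xi_\alpha-j\one}.
\]
Now $\sum_{j\in\Z}\varepsilon_j=s\cdot d-\langle d,d\rangle$, and \eqref{eq:sep} gives $r\cdot d=-\sum_j\sigma(j)\sum_\beta D_{\eta_\beta-j\one}$. Therefore
\[
\lambda(d)+2r\cdot d+2\sum_{j\ge1}\varepsilon_j=\sum_j\sigma(j)\varepsilon_j+r\cdot d=\iota(D),
\]
which proves the first formula.

For the second, transpose the $X_i$, place $A_a^*$ in degree $-a$, and exchange the roles of $u$ and $f$. The triples counted by $Z_d^{\rm PT}$ become the generating triples for $\varphi^T$. The sign of $\Phi(X)$ changes and the words are reversed, but the argument above is unaffected by this. The value of $\lambda$ is unchanged.

Graded quotients of $\operatorname{coker}\varphi^T$ with dimension function $w\mapsto D_{-w}$ are dual to the elements of $\Sub_D(N(\varphi))$. The quadratic terms of the index are unchanged by $w\mapsto-w$. Its linear term for $\varphi^T$ is $-\sum_j\sigma(j)\sum_wK_wD_{w-(1-j)\one}$, which equals the linear term for $\varphi$ because $\sigma(1-j)=-\sigma(j)$. So the second formula is the first one applied to $\varphi^T$.
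\end{proof}

Lemma~\ref{lem:eval} and \eqref{eq:conj} prove Proposition~\ref{prop:wc}.

\subsection{Proof of the correspondence}

\begin{proof}[Proof of Theorem~\ref{thm:loop}]
Fix $p$ and put $v=\sqrt p$. Apply Proposition~\ref{prop:wc} to a free module with one generator over $a$ and no relations. Then $N(\varphi)=0$, and Lemma~\ref{lem:DT} for empty legs, translated to this generator, gives
\[
\bM_a=\bZ\,[\delta_a,0]\,\bZ^{-1}.
\]
In particular the $\bM_a$ commute. By \eqref{eq:prod}, the element $[-\partial d,d]$ commutes with every $[0,d']$, and so with $\bZ$. Also
\[
[h,d]=v^{-h\cdot d}\,[-\partial d,d]\,[h+\partial d,0].
\]
Hence $\Theta$ is conjugation by $\bZ$, and so is multiplicative.

Now apply Proposition~\ref{prop:wc} to $I$, as Lemma~\ref{lem:pres} allows. By Lemma~\ref{lem:DT} and Corollary~\ref{cor:PT},
\[
\bV=\bZ\bW\bZ^{-1}=\Theta(\bW).
\]
Coefficient by coefficient, each assertion of the theorem is an equality of Laurent polynomials in $v$ which do not depend on $p$. These equalities hold at $v=\sqrt p$ for every prime $p$, so they hold identically.
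\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:face}]
At $v=1$ the algebra is commutative, and we may write $[h,d]=y^hq^d$. Then $\bM_a=y_aM_a$ and $\bV=y^gV$. Since $\chi(\Gr_d)=2^{\ell(d)}$, we also have $\bW=y^gW$. Finally,
\[
\Theta(y^gq^d)=y^gq^d\prod_aM_a^{g_a+(\partial d)_a}=y^g\,\hat q^{\,d}\prod_aM_a^{g_a}.\qedhere
\]
\end{proof}

\begin{example}
Let each $\mu_i$ be a single box. Then $I=(x_1x_2,x_2x_3,x_3x_1)$ and $g=\sum_i\delta_{-e_i}-2\delta_0$. The configurations with one PT box form $\Gr_{\delta_0}=\PP^1$, and $\Gamma(\delta_0)$ has one loop. To first order in $d$,
\[
\Theta[g,0]=[g,0]+\sum_i[g,\delta_{-e_i}]-(v+v^{-1})[g,\delta_0].
\]
The last term cancels the term $(v+v^{-1})[g,\delta_0]$ of $\bW$. What remains counts the three ways to add a box to $C$. In particular the loop weight $v+v^{-1}$ is forced.
\end{example}

\section{Orbifold vertices}\label{sec:orb}

Let $G\subset SL_3(\C)$ be a finite abelian group, which we may take to be diagonal. Its character group $\widehat G$ is a quotient of $\Lambda$. Identify the variables $q_a$ along the fibres of $\Lambda\to\widehat G$, and let $g^G$ be the sum of $g$ along these fibres. Up to the normalizing monomial, $V$ becomes the orbifold vertex $V^G$ of \cite{BCY}, and $W$ becomes its PT analogue $W^G$ \cite{Lin}. For $b\in\widehat G$, the series $M^G_b$ is the legless vertex with its colours shifted by $b$.

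\begin{cor}\label{cor:orb}
For every $G$ and every $\mu$,
\[
V^G(\mu;q)=\prod_{b\in\widehat G}(M^G_b)^{g^G_b}\cdot W^G(\mu;\hat q),\qquad
\hat q_b=q_b\prod_{i=1}^3\frac{M^G_{b+e_i}}{M^G_{b-e_i}}.
\]
Suppose that the multiset $\{e_1,e_2,e_3\}$ in $\widehat G$ is stable under negation, as it is for $\Z_n$ with weights $(1,-1,0)$ and for $\Z_2\times\Z_2$. Then $\hat q=q$, and $V^G=M_0^GW^G$ holds if and only if $g^G=\delta_0$.
\end{cor}

\begin{proof}
Each series in Theorem~\ref{thm:face} has finitely many terms of each total degree, so the variables may be identified. Under the extra hypothesis, the factors in $\hat q_b/q_b$ cancel. Then $V^G/W^G=\prod_b(M_b^G)^{g_b^G}$ has linear term $\sum_bg^G_bq_b$, which gives the last claim.
\end{proof}

\begin{example}
Let $G=\Z_n$ act with weights $(1,-1,0)$, and let $c_b$ be the number of cells $(j,l)\in\mu_3$ with $j-l\equiv b \pmod n$. Setting $z_3=1$ in \eqref{eq:g} gives, for all three legs,
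\[
V^G=M^G_0\prod_{b\in\Z_n}(M_b^G)^{c_{b-1}-2c_b+c_{b+1}}\cdot W^G .
\]
The product over $b$ is a factor which also occurs in the formula of \cite{BCY} for $V^G$. It equals $1$ exactly when all the $c_b$ are equal, that is, when $\mu_3$ is multi-regular. This recovers the theorem of \cite{Lin} and shows that its hypothesis is necessary.
\end{example}

\begin{example}
In general the change of variables cannot be avoided. Let $G=\Z_3$ act with weights $(1,1,1)$, and take the single leg with $I=(x_1^3,x_2)$, for which $g^G=\delta_0$. Listing the configurations with at most two boxes gives
\[
V^G/M_0^G=1+q_1+3q_1q_2-q_0q_1+\cdots,\qquad W^G=1+q_1+2q_0q_1+\cdots .
\]
The first series has a negative coefficient, so it cannot count boxes. It is obtained from the second by the substitution
\[
\hat q_0=q_0+\cdots,\qquad \hat q_1=q_1(M^G_2/M^G_0)^3=q_1(1+3q_2-3q_0+\cdots),
\]
in agreement with Corollary~\ref{cor:orb}.
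\end{example}

\end{document}
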